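\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A product formula for the detection of multi-sample\\ aligned signals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An aligned signal has a pattern across the sequences and a shape in time. We find its detection boundary, with the sharp constant, when the pattern and the shape range over any two classes with transitive symmetry groups. The boundary is a Legendre-type product of two one-sample information curves, and an average likelihood ratio attains it. Behind this result is a version of the replica formula for rank-one matrices whose error does not depend on the dimensions, on the classes or on the signal strength. For sparse patterns we obtain one explicit formula that covers all such classes of shapes. In it the boundary of Chan and Walther reappears as the price of pooling a sequence. The product formula extends to arrays of any order.
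\end{abstract}

\section{Introduction}

Suppose that many sequences are recorded along one time or location axis, and that an event leaves its trace in some of them. The trace has a \emph{shape} in time. It also has a \emph{pattern} across the sequences, which says who carries it and how strongly. In the copy number studies of Zhang et al.\ \cite{ZSJL} and Jeng, Cai and Li \cite{JCL}, the shape is an interval and the pattern is a small subset. For this pair Chan and Walther \cite{CW} found the detection boundary, and saw in it an interaction between sparse mixture detection (cf.\ \cite{DJ,Ing}) and multiscale detection (cf.\ \cite{DS}).

One would like to know the rule behind this interaction. How hard is the multi-sample problem, given how hard it is to detect the pattern alone and the shape alone? So far each pair has needed its own analysis. When both are sparse subsets, Butucea and Ingster \cite{BI} found the sharp constant under conditions tying their sizes together, Knight and Chhor \cite{KC} found the rate for all sizes, and Goswami and Mukherjee \cite{GM} found sharp risks for square submatrices and subtensors. El Alaoui and Jordan \cite{EJ} studied patterns and shapes with i.i.d.\ entries and proportional dimensions. For general classes of signals, the bounds of Addario-Berry et al.\ \cite{ABDL} and Abdalla, Paouris and Vershynin \cite{APV} match under additional conditions, and then up to constants.

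In this paper we find the rule. It holds for every class of patterns and every class of shapes that has a transitive symmetry group, and it gives the sharp constant. Nothing is assumed about the dimensions, the sparsity, or any independence between coordinates. Each class enters through one convex function, the Kullback--Leibler information in its one-sample detection problem. The information in the multi-sample problem is an explicit product of these two functions.

The form of the product is not new. It is the replica formula of rank-one estimation, proved for i.i.d.\ entries by Lelarge and Miolane \cite{LM}, Miolane \cite{Mio} and Barbier, Macris and Miolane \cite{BMM}. Reeves \cite{Ree} gave nonasymptotic bounds, and Barbier, Macris and Rush \cite{BMR} allowed some sublinear sparsity. The errors in these results grow with the dimension. Detection is decided when the information is of order one, and so they do not locate the boundary. What is new here is that, after a change of the signal strength by a factor $1+\eps$, the formula holds with an error depending on $\eps$ alone. From Mourrat \cite{Mou} and Chen, Mourrat and Xia \cite{CMX} we take the idea of treating the information as a convex approximate solution of a Hamilton--Jacobi equation. Our contribution is an estimate for this equation that has no scale of its own, together with a way of finding the scale at which to apply it.

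The product formula and the optimal test are stated in Section~\ref{sec2}. In Section~\ref{sec3} we evaluate the formula, and extend the boundary of \cite{CW} from intervals to general shapes. Section~\ref{sec4} treats arrays of higher order, unknown classes and correlated noise. The proofs are in Sections \ref{sec5} and \ref{sec6} and the Appendix.

\section{Main results}\label{sec2}

We observe $N$ sequences of length $T$,
\begin{equation}\label{model}
X_{nt}=\sqrt\lambda\,a_nu_t+Z_{nt},\qquad Z_{nt}\mbox{ i.i.d. }\mathrm N(0,1).
\end{equation}
Under $H_0$, $\lambda=0$. Under $H_1$, $\lambda>0$, and the unknown pattern $a$ and shape $u$ belong to given classes $\cA\subset\mathbf R^N$ and $\cU\subset\mathbf R^T$ of unit vectors. The Type II error probability of a test is its supremum over $\cA$ and $\cU$.

We call a class of unit vectors \emph{homogeneous} if it is an orbit of a compact group of orthogonal matrices. It then carries a unique invariant probability measure, which we call uniform. Examples are the permutations of a fixed vector, the cyclic translates of a template in one or more dimensions, and the unit sphere. Others are the normalized indicators of all $k$-subsets, of the root-to-leaf paths in a regular tree, and of the copies of a graph in the complete graph. If $\cA$ and $\cU$ are homogeneous, then so is $\cA\otimes\cU=\{au^\top: a\in\cA,u\in\cU\}$. Given the number of carriers, the one-interval model of \cite{CW} is (\ref{model}) with subsets as patterns and intervals as shapes.

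\subsection{The information in aligned signals}

Let $\theta$ be uniform on a homogeneous class $\Theta$, and let $Z$ be an independent standard normal vector. The average likelihood ratio (ALR) and the \emph{information curve} of $\Theta$ are
\[
L_\lambda(w)=E\exp\big(\sqrt\lambda\,\langle\theta,w\rangle-\lambda/2\big),\qquad
K_\Theta(\lambda)=E\log L_\lambda(\sqrt\lambda\,\theta+Z).
\]
Thus $K_\Theta(\lambda)$ is the Kullback--Leibler divergence of $\sqrt\lambda\,\theta+Z$ from $Z$. It is convex, vanishes at $0$ and has slope in $[0,\frac12]$; see Section~\ref{sec51}. We call any function on $[0,\infty)$ with these properties a \emph{curve}. Every curve satisfies
\begin{equation}\label{star}
F(cx)\ge cF(x)\qquad\mbox{for }c\ge1.
\end{equation}
For curves $F$ and $G$, let $F^*(r)=\sup_{x\ge0}[xr/2-F(x)]$, $0\le r\le1$, and
\begin{align}
(F\odot G)(\lambda)&=\sup_{0\le r,q\le1}\Big[\frac{\lambda rq}2-F^*(r)-G^*(q)\Big]\label{prod}\\
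&=\sup_{0\le r\le1}\big[G(\lambda r)-F^*(r)\big].\label{prod2}
\end{align}
The two expressions agree by convex duality, and $F\odot G=G\odot F$ is again a curve.

\begin{thm}\label{thm1}
There is an absolute constant $C$ with the following property. Let $\cA$ and $\cU$ be homogeneous, $K=K_{\cA\otimes\cU}$ and $\Psi=K_\cA\odot K_\cU$. Then for all $\lambda\ge0$ and $0<\eps\le1$,
\begin{equation}\label{main}
\Psi\Big(\frac\lambda{1+\eps}\Big)-C\eps^{-14}\le K(\lambda)\le\Psi\big((1+\eps)\lambda\big)+C\eps^{-14}.
\end{equation}
\end{thm}

We have not tried to optimize the exponent 14. Formula (\ref{prod2}) can be read as follows. Learning the pattern to squared correlation $r$ costs $K_\cA^*(r)$ units of information. Pooling the sequences accordingly leaves a one-sample problem for the shape, with strength $\lambda r$. Theorem~\ref{thm1} says that the best such trade can be realized, and that nothing does better.

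Write $F\simeq\widetilde F$ if $F(x)\le\widetilde F((1+\eps)x)+C_\eps$ and $\widetilde F(x)\le F((1+\eps)x)+C_\eps$ for all $x\ge0$ and $0<\eps\le1$, where $C_\eps$ depends only on $\eps$ and not on the classes or dimensions in question. Theorem~\ref{thm1} then reads
\[
K_{\cA\otimes\cU}\simeq K_\cA\odot K_\cU.
\]
By (\ref{prod2}) and symmetry, $\odot$ respects $\simeq$ in each argument.

\subsection{Optimal detection with the ALR test}

For $s>0$, the solution of $\Psi(\lambda)=s$ is
\begin{equation}\label{bound}
\lambda_*(s)=\inf_{0<r,q\le1}\frac{2\,[\,s+K_\cA^*(r)+K_\cU^*(q)\,]}{rq}.
\end{equation}
This is the detection boundary at level $e^{-s}$. Below, $L_\lambda$ is the ALR of $\cA\otimes\cU$.

\begin{thm}\label{thm2}
Let $\cA$ and $\cU$ be homogeneous, $0<\eps\le1$ and $s\ge C\eps^{-15}$, where $C$ is a large enough absolute constant.

{\rm(a)} Let $\lambda^\circ=(1+\eps)(1+\eps/10)^{-2}\lambda_*(s)$. The test that rejects when $L_{\lambda^\circ}(X)\ge e^s$ has level $e^{-s}$. Its Type II error probability is at most $e^{-\eps^2s/50}$ for all $\lambda\ge(1+\eps)\lambda_*(s)$.

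{\rm(b)} If $\lambda\le\lambda_*(s)/(1+\eps)$, then every test of level $e^{-s}$ has Type II error probability at least $1-e^{-\eps^2s/50}$.
\end{thm}

As in \cite{CW}, the ALR is aimed at alternatives close to the boundary. Since the condition on $s$ does not involve the dimensions, Theorem~\ref{thm2} also decides when
\begin{equation}\label{cons}
P(\mbox{Type I error})+P(\mbox{Type II error})\to0
\end{equation}
is possible along a sequence of problems.

\begin{cor}\label{cor1}
Let $T$, $\lambda$ and the homogeneous classes $\cA$, $\cU$ depend on $N$ in any way, and fix $\eps>0$. If $\Psi(\lambda/(1+\eps))\to\infty$, then an ALR test achieves {\rm(\ref{cons})}. If $\Psi((1+\eps)\lambda)$ is bounded, then no test does.
\end{cor}

These are statements about information. For some classes the ALR is expensive to compute, and we make no claim about fast tests.

\section{Explicit detection boundaries}\label{sec3}

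\subsection{One-sample curves}

To use (\ref{bound}) it is enough to know the two curves up to $\simeq$. We need the following three, which are derived in the Appendix. Let $\nu=\mathrm N(0,1)$.

\begin{thm}\label{thm3}
{\rm(a)} If $\Theta$ consists of the permutations of a unit vector $a\in\mathbf R^N$, then $K_\Theta\simeq\Lambda$, where $\Lambda(x)$ is $N$ times the Kullback--Leibler divergence of $N^{-1}\sum_n\mathrm N(\sqrt x\,a_n,1)$ from $\nu$.

{\rm(b)} If $\Theta$ consists of $M$ orthonormal vectors, then $K_\Theta(x)\simeq(x/2-\log M)_+$. The same holds, with $M=T/\ell$, for the normalized indicators of the cyclic intervals of length $\ell$ in $\{1,\ldots,T\}$.

{\rm(c)} If $\Theta$ is the unit sphere of $\mathbf R^d$, then $K_\Theta(x)\simeq S_d(x):=[x-d\log(1+x/d)]/2$.
\end{thm}

The conjugate of the curve in (b) is $q\log M$, and a convex function of $q$ is largest at an endpoint. So for any curve $F$,
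\begin{equation}\label{rem}
F\odot(x/2-\log M)_+=(F-\log M)_+.
\end{equation}
Hence for intervals and any homogeneous class of patterns, the boundary is where the information in the pattern equals $s+\log(T/\ell)$. For two permutation classes, such as submatrices of any size, (\ref{bound}) involves only one-dimensional integrals. For two spheres, $S_d^*(r)=-\frac d2[r+\log(1-r)]$, so $S_N\odot S_T$ is positive exactly when $\lambda>\sqrt{NT}$. This is the familiar threshold for the top singular value.

\subsection{Sparse patterns with general shapes}

Let $k=\lfloor N^{1-\beta}\rfloor$ with $\frac12<\beta<1$. Suppose that $k$ unknown sequences have mean $\mu u$, with $u\in\cU$, and that the others have mean zero. Then $\lambda=k\mu^2$. Let
\[
\rho(\zeta)=\begin{cases}\beta-(1-\zeta)/2,&\mbox{if }0\le\zeta\le1-4\beta/3,\\
(\sqrt{1-\zeta}-\sqrt{1-\zeta-\beta})^2,&\mbox{if }\max(0,1-4\beta/3)\le\zeta\le1-\beta,\end{cases}
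\]
so that $\sqrt{2\rho(\zeta)\log N}$ is asymptotic to the boundary $b_N(\beta,\zeta)$ of \cite{CW}. For real $1\le j\le k$, let $c_j=j\,\rho(\log j/\log N)\log N$.

\begin{thm}\label{thm4}
Let $\cU=\cU_N$ be any homogeneous classes, $G=K_\cU$, and
\begin{equation}\label{mustar}
\mu_*^2=\min_{1\le j\le k}\frac{G^{-1}(c_j)}j.
\end{equation}
Fix $\eps>0$. If $\mu^2\ge(1+\eps)\mu_*^2$, then an ALR test achieves {\rm(\ref{cons})}. If $\mu^2\le\mu_*^2/(1+\eps)$, then no test does.
\end{thm}

Thus pooling $j$ carriers costs $c_j$, or about $b_N^2/2$ for each of them, whatever the shapes may be. The signal is detectable when, for some $j$, the information in a single sequence of strength $j\mu^2$ pays this cost.

Since $c_j\to\infty$, replacing $G$ by an equivalent curve changes $\mu_*$ by a factor $1+o(1)$. For a known shape, $G^{-1}(w)=2w$ and $j=1$ is best, which gives the boundary of Ingster \cite{Ing} and Donoho and Jin \cite{DJ}. For intervals with $\log(T/\ell)=N^\zeta$, we can take $G^{-1}(w)=2(w+N^\zeta)$. If $\zeta<1-\beta$, then $j=N^\zeta$ is asymptotically best and $\mu_*\sim b_N(\beta,\zeta)$. If $\zeta>1-\beta$, then $j=k$ is best and $\mu_*^2\sim2N^{\zeta+\beta-1}$. In this last case the boundary in \cite{CW} was specified up to a constant.

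\subsection{An example}

Let the time axis consist of $M$ windows of length $d$. Suppose that the carriers share a signal in one window, and that its shape is completely unknown. Then $\cU$ is the product of $M$ orthonormal vectors and a sphere. By Theorem~\ref{thm1} and (\ref{rem}), $G\simeq(S_d-\log M)_+$. Let $\log M\sim N^\zeta$ and $d\sim N^\kappa$. From
\[
\max(2w,2\sqrt{dw})\le S_d^{-1}(w)\le2w+2\sqrt{dw}
\]
and (\ref{mustar}), we get
\[
\mu_*^2\sim\begin{cases}
2\rho(\zeta\vee\kappa)\log N,&\mbox{if }\zeta\vee\kappa<1-\beta,\\
2k^{-1}\sqrt{d\,(\beta k\log N+\log M)},&\mbox{if }\kappa>\zeta\vee(1-\beta),\\
2k^{-1}\log M,&\mbox{if }\zeta>\kappa\vee(1-\beta).
\end{cases}
\]
The minimum is attained asymptotically at $j=N^{\zeta\vee\kappa}$ in the first case and at $j=k$ in the other two. Ignorance of the shape therefore costs nothing while $\kappa<\zeta$. In the first case, $d$ unknown shape parameters cost as much as $e^d$ unknown locations.

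\section{Extensions}\label{sec4}

Signals may be aligned in more than one direction, for example over subjects, locations and times. Because products of homogeneous classes are homogeneous, Theorem~\ref{thm1} and (\ref{prod2}) give the following by induction.

\begin{cor}\label{cor2}
For fixed $m$ and homogeneous classes $\Theta_1,\ldots,\Theta_m$,
\[
K_{\Theta_1\otimes\cdots\otimes\Theta_m}(\lambda)\simeq\sup_{0\le q_i\le1}\Big[\frac{\lambda q_1\cdots q_m}2-\sum_{i=1}^mK_{\Theta_i}^*(q_i)\Big].
\]
\end{cor}

Corollary~\ref{cor1} holds with this curve in place of $\Psi$, by the same proof.

If the pair of classes is only known to belong to a countable list, as with intervals of unknown length, we give the $i$th pair a weight $w_i$, with $\sum w_i=1$, and apply its ALR test at level $w_ie^{-s}$. The combined test has level $e^{-s}$ and attains the boundary $\lambda_*(s+\log w_i^{-1})$ for the $i$th pair. In Theorem~\ref{thm4} the information above the boundary is at least of order $\log N$, so a list of $N^{o(1)}$ classes of shapes can be searched at no cost.

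Noise with a known covariance $\Sigma_1\otimes\Sigma_2$ reduces to (\ref{model}) by whitening. The rescaled classes stay homogeneous if $\Sigma_1$ and $\Sigma_2$ commute with the two groups. This covers equicorrelated sequences, and cyclically stationary noise with a template at an unknown location.

A class lying between two homogeneous classes with equivalent curves inherits their boundary. Noncyclic intervals are an example, by Theorem~\ref{thm3}(b). Beyond such inclusions and unions, we do not treat classes without symmetry.

\section{Proof of Theorem \ref{thm1}}\label{sec5}

Let $F=K_\cA$ and $G=K_\cU$. The letter $C$ denotes absolute constants that may change from line to line. We add side observations of $a$ and $u$ in Section~\ref{sec51}, and show in Section~\ref{sec52} that the information then nearly satisfies a first-order differential equation. The lower bound is proved in Section~\ref{sec53}. It is used in the proof of the upper bound in Section~\ref{sec54}.

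\subsection{Side observations}\label{sec51}

Let $a$ and $u$ be independent and uniform, and let $\theta_0=au^\top$, $\theta_1=a$, $\theta_2=u$. For $p=(p_0,p_1,p_2)=(\lambda,x,y)\in[0,\infty)^3$, we observe $Y_i=\sqrt{p_i}\,\theta_i+Z_i$, $i=0,1,2$, with independent standard normal noise. Let $L_p$ be the likelihood ratio of $Y=(Y_0,Y_1,Y_2)$ against pure noise, and $f(p)=E\log L_p$. Then
\[
f(\lambda,0,0)=K(\lambda),\qquad f(0,x,y)=F(x)+G(y).
\]
Let $m_i$ be the posterior mean of $\theta_i$, and $C_{ij}$ the posterior covariance of $\theta_i$ and $\theta_j$. With $|\cdot|$ the Euclidean norm of a vector or array, we have the standard identities
\begin{equation}\label{immse}
\partial_if=\tfrac12E|m_i|^2,\qquad\partial_i\partial_jf=\tfrac12E|C_{ij}|^2;
\end{equation}
see \cite{GSV,PP}. Indeed, raising $p_j$ amounts to observing $\theta_j$ in white noise for a longer time. During this time $\log L_p$ has drift $|m_j|^2/2$, and $m_i$ is a martingale with diffusion matrix $C_{ij}$. As the signals are bounded, $f$ is twice continuously differentiable up to the boundary.

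Let $\Sigma=(C_{ij})$, and let $D$ be diagonal with the value $v_i$ on the $i$th block. Then $\sum v_iv_j|C_{ij}|^2=|\Sigma^{1/2}D\Sigma^{1/2}|^2\ge0$, so $f$ is convex. Put
\[
h=E|m_0|^2,\qquad r=E|m_1|^2,\qquad q=E|m_2|^2,\qquad V=\lambda h+xr+yq.
\]
Thus $2\nabla f=(h,r,q)\in[0,1]^3$. By (\ref{immse}), $h$, $r$, $q$ and $V$ are nondecreasing in each coordinate of $p$. The same identities show that $K_\Theta$ and $\Lambda$ are curves. Also $F(x)>0$ for $x>0$, since the signal changes the second moment of the observation. So $F$ and $G$ increase strictly to infinity.

\subsection{Factorization of the posterior mean}\label{sec52}

We shall show that $h$ is close to $rq$. Homogeneity is used in this section only through the next lemma.

\begin{lem}\label{lem1}
Let $t>0$ and $p'=p+(0,t,0)$. Then at $p$,
\[
\big(E|m_1|^4\big)^{1/2}\le r(p')+4\sqrt{V(p')}/t.
\]
The same holds for $m_2$, with $q$ in place of $r$ and $p'=p+(0,0,t)$.
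\end{lem}

\begin{proof}
By homogeneity, the conditional law of $\log L_p$ given $(a,u)$ does not depend on $(a,u)$. Its gradient in $Z_i$ is $\sqrt{p_i}\,m_i$. So the Gaussian Poincar\'e inequality gives
\begin{equation}\label{var}
\Var(\log L_p)\le V(p).
\end{equation}
By sufficiency, the experiment $p'$ can be realized by adding to $Y$ an observation $Y'=\sqrt t\,a+Z'$ with new noise. Let $\Delta=\log L_{p'}-\log L_p$. Then $E(\Delta|Y)$ is the divergence of the conditional law of $Y'$ from the standard normal. A law with mean $m$ has divergence at least $|m|^2/2$, so $E(\Delta|Y)\ge t|m_1|^2/2$. Hence
\[
\tfrac t2\big(E|m_1|^4\big)^{1/2}\le(E\Delta^2)^{1/2}\le E\Delta+(\Var\Delta)^{1/2}\le\tfrac t2\,r(p')+2\sqrt{V(p')},
\]
by (\ref{var}) and the convexity of $f$.
\end{proof}

\begin{lem}\label{lem2}
Fix $\lambda$, and let $\Av$ denote the average over $(x,y)\in[x_0,x_0+\sigma_1]\times[y_0,y_0+\sigma_2]$. Suppose that $r\le R$, $q\le Q$ and $1\vee V\le\bar V$ at $(\lambda,x_0+2\sigma_1,y_0+2\sigma_2)$. If $0<\eta\le1$ and
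\begin{equation}\label{cond}
\eta^2\min(\sigma_1R,\sigma_2Q)\ge\sqrt{\bar V},
\end{equation}
then
\begin{align}
\Av|h-rq|&\le37\eta RQ,\label{fac}\\
\Av h&\ge(\Av r)(\Av q)-37\eta RQ.\label{super}
\end{align}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem1} with $t=\eta\sigma_1$. By (\ref{cond}), $4\sqrt{\bar V}/t\le4\eta R$, so
\[
\Var(|m_1|^2)\le[r(p')+4\eta R]^2-r(p)^2\le r(p')^2-r(p)^2+24\eta R^2.
\]
When we average over $x$, the difference $r(p')^2-r(p)^2$ telescopes and contributes at most $\eta R^2$. Hence $\Av\Var(|m_1|^2)\le25\eta R^2$, and likewise $\Av\Var(|m_2|^2)\le25\eta Q^2$. Let $w=E(|m_1|^2|m_2|^2)$. By the Cauchy--Schwarz inequality,
\[
\Av|w-rq|\le25\eta RQ,\qquad\Av w\le26RQ.
\]
Next, $m_0=m_1m_2^\top+C_{12}$. So with $c^2=E|C_{12}|^2$, we have $|h-w|\le2c\sqrt w+c^2$. By (\ref{immse}), $c^2=\partial r/\partial y$, and therefore $\Av c^2\le R/\sigma_2\le\eta^2RQ$. It follows that $\Av|h-w|\le(2\sqrt{26}+1)\eta RQ$, which proves (\ref{fac}).

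Both $r$ and $q$ are nondecreasing in $x$ and $y$. Such functions are positively correlated under a product measure, by the inequality of Harris \cite{Har}. So $\Av(rq)\ge(\Av r)(\Av q)$, and (\ref{super}) follows.
\end{proof}

\subsection{The lower bound}\label{sec53}

We prove a version that starts from any $\lambda_0\ge0$. Let $\psi(x,y)=f(\lambda_0,x,y)$, and
\[
\psi^*(r_1,q_1)=\sup_{x,y\ge0}\Big[\frac{xr_1+yq_1}2-\psi(x,y)\Big],\qquad
H(\lambda_0,\tau)=\max_{0\le r_1,q_1\le1}\Big[\frac{\tau r_1q_1}2-\psi^*(r_1,q_1)\Big].
\]
The maximum is attained because $\psi^*$ is lower semicontinuous. Note that $H(0,\tau)=\Psi(\tau)$.

\begin{lem}\label{lem3}
Let $\tau>0$, let $(r_0,q_0)$ attain $H=H(\lambda_0,\tau)$, and put $W=\tau r_0q_0$ and $B=1+\lambda_0/\tau$. Then
\[
K(\lambda_0+\tau)\ge H-CB^{1/15}W^{14/15}.
\]
\end{lem}

\begin{proof}
Since $\psi^*\ge-\psi(0,0)$,
\begin{equation}\label{triv}
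K(\lambda_0)\ge H-W/2.
\end{equation}
We may therefore assume that $W>0$, that $\kappa:=(2B/W)^{1/15}<\frac14$, and that $K(\lambda_0+\tau)\le H$.

We first show that $f$ is of controlled size on the scales $\bar x=\tau q_0$ and $\bar y=\tau r_0$. Let $(r_1,q_1)=2\nabla\psi(\bar x,\bar y)$, so that $\psi^*(r_1,q_1)=(\bar xr_1+\bar yq_1)/2-\psi(\bar x,\bar y)$. Move the maximizer $(r_0,q_0)$ infinitesimally toward $(r_1,q_1)$. By the convexity of $\psi^*$,
\[
\tfrac12[\bar x(r_1-r_0)+\bar y(q_1-q_0)]\le\psi^*(r_1,q_1)-\psi^*(r_0,q_0).
\]
As $\psi^*(r_0,q_0)=W/2-H$, this says that $\psi(\bar x,\bar y)\le H+W/2$.

Now rescale, and let
\[
g(t,v_1,v_2)=\frac2W\big[f(\lambda_0+\tau t,\bar xv_1,\bar yv_2)-H\big],\qquad
\nabla g=\Big(\frac h{r_0q_0},\frac r{r_0},\frac q{q_0}\Big).
\]
We have $g(0,1,1)\le1$ and $g(1,0,0)\le0$, and $g\ge-1$ by (\ref{triv}). By the definition of $\psi^*$,
\begin{equation}\label{init}
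g(0,v_1,v_2)\ge v_1+v_2-1.
\end{equation}
Convexity and monotonicity give $|g|\le1$ where $t+(v_1\vee v_2)\le1$. Hence where $t+(v_1\vee v_2)\le1-\kappa$, the partial derivatives of $g$ are at most $2/\kappa$, and $V\le6BW/\kappa$.

Let $t_0=1-3\kappa$. For $t+(v_1\vee v_2)\le t_0$, let $\tilde g(t,v_1,v_2)$ be the average of $g(t,\cdot,\cdot)$ over $[v_1,v_1+\kappa^2]\times[v_2,v_2+\kappa^2]$, and write $\nabla\tilde g=(\tilde h,\tilde r,\tilde q)$. We apply Lemma~\ref{lem2} with
\[
\sigma_1=\kappa^2\bar x,\quad\sigma_2=\kappa^2\bar y,\quad R=2r_0/\kappa,\quad Q=2q_0/\kappa,\quad\bar V=6BW/\kappa,\quad\eta=\kappa^3.
\]
Condition (\ref{cond}) reads $4\kappa^{15}W\ge6B$, and it holds. By (\ref{super}), $\tilde h\ge\tilde r\tilde q-148\kappa$. For nonnegative numbers, $\tilde r\tilde q+(1-\tilde r)_++(1-\tilde q)_+\ge1$. Hence
\begin{equation}\label{lin}
\tilde h+(1-\tilde r)_++(1-\tilde q)_+\ge1-148\kappa.
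\end{equation}

Consider the continuous function
\[
J(t)=\min_{0\le v_1,v_2\le t_0-t}[\tilde g(t,v_1,v_2)-v_1-v_2],\qquad0\le t\le t_0.
\]
Let $t>0$, and evaluate $\tilde r$ and $\tilde q$ at a minimizer $(v_1,v_2)$. For small $\delta>0$, the point $(v_1+\delta\mathbf I_{\{\tilde r<1\}},v_2+\delta\mathbf I_{\{\tilde q<1\}})$ is allowed at time $t-\delta$. By (\ref{lin}),
\[
J(t-\delta)\le J(t)-\delta(1-148\kappa)+o(\delta).
\]
So $J(t_0)\ge J(0)+t_0-148\kappa$. Since $\tilde g\ge g$, (\ref{init}) gives $J(0)\ge-1$, and therefore $\tilde g(t_0,0,0)\ge-151\kappa$. Finally, the bound on the derivatives gives $\tilde g(t_0,0,0)\le g(t_0,0,0)+4\kappa$. Hence $g(1,0,0)\ge-155\kappa$, which is the claim.
\end{proof}

The error in Lemma~\ref{lem3} involves the derivative of $H$, which can be much larger than $H$. We remove it by increasing $\tau$ slightly.

\begin{lem}\label{lem4}
For $\lambda_0\ge0$, $\tau>0$ and $0<\eps\le1$,
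\[
H(\lambda_0,\tau)\le K\big(\lambda_0+(1+\eps)\tau\big)+C(1+\lambda_0/\tau)\eps^{-14}.
\]
\end{lem}

\begin{proof}
Let $z(t)=H(\lambda_0,t)-K(\lambda_0+(1+\eps)\tau)$ and $B=1+\lambda_0/\tau$. We may assume that $z(\tau)>0$. The function $z$ is finite, convex and nondecreasing. Where it is differentiable, its derivative is $r_0q_0/2$, with $(r_0,q_0)$ a maximizer at $t$. So by Lemma~\ref{lem3}, for almost every $t\in[\tau,(1+\eps)\tau]$,
\[
z(t)\le CB^{1/15}[tz'(t)]^{14/15},\qquad\mbox{that is,}\qquad-t\frac d{dt}z(t)^{-1/14}\ge C^{-1}B^{-1/14}.
\]
Integration gives $z(\tau)^{-1/14}\ge C^{-1}B^{-1/14}\log(1+\eps)$.
\end{proof}

Taking $\lambda_0=0$ and $\tau=\lambda/(1+\eps)$ proves the first inequality in (\ref{main}).

\subsection{The upper bound}\label{sec54}

Since $\Psi\ge0$, we may assume that $K(\lambda)\ge C_1\eps^{-11}$, for an absolute constant $C_1$ as large as we please. We shall find a point near $(\lambda,0,0)$ at which $h$ is close to $rq$, and use the tangent plane of $f$ there.

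\emph{Step} 1: \emph{A point of moderate growth.} We argue as in Borel's growth lemma; see \cite{Hay}. Starting from $\lambda$, replace the current value $t$ by $t(1+K(t)^{-1/11})$ as long as doing so more than doubles $K$. The values stay below $\lambda\exp(17K(\lambda)^{-1/11})$, where $K$ is finite, so the process stops. We obtain $\lambda_1$ such that, with $W=K(\lambda_1)$ and $\delta=W^{-1/11}$,
\begin{equation}\label{borel}
\lambda\le\lambda_1\le\lambda\exp\big(17K(\lambda)^{-1/11}\big),\qquad K\big((1+\delta)\lambda_1\big)\le2W.
\end{equation}

\emph{Step} 2: \emph{The scales of $x$ and $y$.} Let $\tau=\delta\lambda_1/3$ and $\lambda_0=\lambda_1+\tau$. By Lemma~\ref{lem4} with $\eps=1$ and (\ref{borel}),
\[
H(\lambda_0,\tau)\le2W+C/\delta\le3W.
\]
Let $(\bar x,\bar y)$ minimize $\psi=f(\lambda_0,\cdot,\cdot)$ on the hyperbola $xy=\tau W$. The minimum exists because $\psi(x,y)\ge F(x)+G(y)$. Let $(r_1,q_1)=2\nabla\psi(\bar x,\bar y)$. By the first-order condition, $\bar xr_1$ and $\bar yq_1$ have a common value $v$. Then $\psi^*(r_1,q_1)=v-\psi(\bar x,\bar y)$ and $\tau r_1q_1=v^2/W$. Hence
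\[
3W\ge H(\lambda_0,\tau)\ge\frac{v^2}{2W}-v+\psi(\bar x,\bar y)\ge\psi(\bar x,\bar y)-\frac W2.
\]
So $0\le f\le4W$ on $[0,\lambda_0]\times[0,\bar x]\times[0,\bar y]$. By convexity, at $(\lambda_1,\bar x/2,\bar y/2)$,
\[
h\le8W/\tau,\qquad r\le R:=16W/\bar x,\qquad q\le Q:=16W/\bar y,\qquad V\le\bar V:=40W/\delta.
\]

\emph{Step} 3: \emph{The tangent plane.} Apply Lemma~\ref{lem2} at $\lambda_1$ to the rectangle $[0,\delta\bar x]\times[0,\delta\bar y]$, with $\eta=\delta^2$. Here $\delta\le\frac14$, and condition (\ref{cond}) reads $256\delta^{11}W\ge40$, which holds. Since $RQ=256W/\tau$, (\ref{fac}) gives a point $p=(\lambda_1,x,y)$ in the rectangle at which
\[
\lambda_1h\le\lambda_1rq+C\delta W,\qquad xr+yq\le32\delta W,\qquad f(p)\ge W.
\]
By the convexity of $f$, for all $x',y'\ge0$,
\[
F(x')+G(y')=f(0,x',y')\ge f(p)-\frac{\lambda_1h}2+\frac{(x'-x)r}2+\frac{(y'-y)q}2.
\]
Rearranging and maximizing over $x'$ and $y'$, we get
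\[
F^*(r)+G^*(q)\le\lambda_1rq/2-W+C\delta W.
\]
Therefore $\Psi(\lambda_1)\ge(1-C\delta)W$. By (\ref{star}), $\Psi(\lambda_1/(1-C\delta))\ge W\ge K(\lambda)$. By (\ref{borel}), $\lambda_1/(1-C\delta)\le(1+\eps)\lambda$ if $C_1$ is large enough. This proves the second inequality in (\ref{main}).\qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm4} and Corollary \ref{cor1}}\label{sec6}

\subsection{Proof of Theorem \ref{thm2}}

For $0<c<1$, let $U_c\phi(w)=E\phi(cw+\sqrt{1-c^2}\,Z)$. Borell's reverse hypercontractive inequality \cite{Bor} states that for $\phi\ge0$, with norms taken under the standard normal law,
\begin{equation}\label{rev}
\|U_c\phi\|_{b'}\ge\|\phi\|_b\qquad\mbox{if }b'<b<1\mbox{ and }c^2\le\frac{1-b}{1-b'}.
\end{equation}
Here $\|\phi\|_0=\exp E\log\phi$. Its use for converses in testing is due to Liu, van Handel and Verd\'u \cite{LHV}. Let $\eta=\eps/10$ and $c^2=1/(1+\eta)$, and note that $(1+\eps)/(1+\eta)^2\ge1+\eps/2$. Let $\theta\in\cA\otimes\cU$.

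(a) The level is at most $e^{-s}$ by Markov's inequality. Let $\lambda'=(1+\eta)\lambda^\circ$, so that $U_cL_{\lambda'}=L_{\lambda^\circ}$ and $c^2\lambda\ge\lambda'$. The function $t\mapsto E\log L_{\lambda'}(t\theta+Z)$ is convex and is nonpositive at $0$. By homogeneity it equals $K(\lambda')\ge0$ at $\sqrt{\lambda'}$. So it is at least $K(\lambda')$ at $c\sqrt\lambda$. Apply (\ref{rev}) to $\phi=L_{\lambda'}(c\sqrt\lambda\,\theta+\cdot)$, with $b=0$ and $b'=-\eta$. This gives
\[
E\,L_{\lambda^\circ}(\sqrt\lambda\,\theta+Z)^{-\eta}\le e^{-\eta K(\lambda')}.
\]
Hence the Type II error probability is at most $e^{-\eta[K(\lambda')-s]}$. By Theorem~\ref{thm1} and (\ref{star}),
\[
K(\lambda')\ge\Psi(\lambda^\circ)-C\eps^{-14}\ge(1+\eps/2)s-C\eps^{-14}\ge(1+\eps/4)s.
\]

(b) Let $\phi$ be a test of level $e^{-s}$ with power at least $\gamma>0$ against every $\sqrt\lambda\,\theta$. Apply (\ref{rev}) to $\phi(\sqrt\lambda\,\theta+\cdot)$, with $b=1-c^2$ and $b'=0$. Since $\phi^b\ge\phi$,
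\[
E\log U_c\phi\big(\sqrt{(1+\eta)\lambda}\,\theta+Z\big)\ge b^{-1}\log\gamma.
\]
The function $e^sU_c\phi$ has mean at most 1 under $H_0$. Averaging over $\theta$ and using the variational formula for the divergence, we get $K((1+\eta)\lambda)\ge s+b^{-1}\log\gamma$. By Theorem~\ref{thm1} and (\ref{star}),
\[
K((1+\eta)\lambda)\le\frac s{1+\eps/2}+C\eps^{-14}\le(1-\eps/4)s.
\]
As $b\ge\eps/11$, it follows that $\gamma\le e^{-\eps^2s/44}$.\qed

\subsection{Proof of Corollary \ref{cor1}}

We may assume that $\eps\le1$. For the first claim, apply Theorem~\ref{thm2}(a) with $s=\Psi(\lambda/(1+\eps))$. For the second, suppose that the tests have levels $e^{-s}$ with $s\to\infty$. Then eventually $(1+\eps)\lambda\le\lambda_*(s)$, and Theorem~\ref{thm2}(b) applies.\qed

\subsection{Proof of Theorem \ref{thm4}}

By Theorem~\ref{thm3}(a), $\Psi\simeq\Lambda\odot G$. Write $\Lambda_t$ for the value of $\Lambda$ at $\mu^2=2t\log N$. Then
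\begin{equation}\label{LG}
(\Lambda\odot G)(k\mu^2)=\sup_{0\le j\le k}[G(j\mu^2)-\Lambda^*(j/k)],\qquad
\Lambda^*(j/k)=\sup_{t\ge0}[jt\log N-\Lambda_t].
\end{equation}

We first show that for fixed $0<t<\beta$,
\begin{equation}\label{gam}
\Lambda_t=N^{\gamma(t)+o(1)},\qquad
\gamma(t)=\begin{cases}1-2\beta+2t,&\mbox{if }t\le\beta/3,\\1-(t+\beta)^2/(4t),&\mbox{if }t>\beta/3.\end{cases}
\end{equation}
Let $\pi=k/N$ and $L(z)=e^{\mu z-\mu^2/2}$. Then $\Lambda_t=N\int\varphi(\pi(L-1))\,d\nu$, where $\varphi(w)=(1+w)\log(1+w)-w$. For each $0<\eta<1$, the function $\varphi$ lies on $[-\frac12,\infty)$ between constant multiples of $\min(w^2,|w|)$ and $\min(w^2,|w|^{1+\eta})$. The region $\{L\le2\}$ contributes at most $N^{1-2\beta}$, which is negligible. Elsewhere, at $z=v\sqrt{2\log N}$, we have $\pi(L-1)=N^{e(v)+o(1)}$ with $e(v)=2v\sqrt t-t-\beta$. By Laplace's method, the exponent of $\Lambda_t$ is
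\[
1+\max_v\big[\min\{e(v),2e(v)\}-v^2\big].
\]
The maximum is at $v=2\sqrt t$ if $t\le\beta/3$, and at the zero of $e$ otherwise. This proves (\ref{gam}). The function $\gamma$ is continuous and strictly increasing, and $\gamma(\rho(\zeta))=\zeta$.

Next we claim that
\begin{equation}\label{cj}
\Lambda^*(j/k)\sim c_j\qquad\mbox{uniformly over }1\le j\le k.
\end{equation}
It is enough to consider sequences with $\log j/\log N\to\zeta$. If $0<t<\rho(\zeta)$, then $\Lambda_t=o(j)$ by (\ref{gam}), and this gives the lower bound in (\ref{cj}). For the upper bound there are two cases.

\emph{Case} 1: $\zeta<1-\beta$. Let $\rho(\zeta)<t_1<\beta$. By (\ref{gam}) and (\ref{star}), $\Lambda_t\ge jt\log N$ for all $t\ge t_1$ when $N$ is large. So $\Lambda^*(j/k)\le jt_1\log N$.

\emph{Case} 2: $\zeta=1-\beta$, so that $\rho(\zeta)=\beta$. The difference $x/2-\Lambda(x)$ is $N$ times the mutual information between a Bernoulli$(\pi)$ variable and its noisy version. It is therefore at most $k\log(eN/k)$. Together with $\Lambda\ge0$, this gives $\Lambda^*(j/k)\le j\log(eN/k)\sim j\beta\log N$.

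Since $\eps$ is arbitrary, by Corollary~\ref{cor1} it remains to evaluate (\ref{LG}) on the two sides of $\mu_*$. Let $\mu^2\ge(1+\eps)\mu_*^2$, and let $j$ attain (\ref{mustar}). By (\ref{star}), $G(j\mu^2)\ge(1+\eps)c_j$. So by (\ref{cj}), the supremum is at least $[\eps+o(1)]c_j$, and $c_j\ge\rho(0)\log N\to\infty$.

Now let $\mu^2\le\mu_*^2/(1+\eps)$. For $1\le j\le k$ we have $G(j\mu^2)\le c_j/(1+\eps)$, so these $j$ give negative values when $N$ is large. For $j<1$, let $t=\rho(0)/(1+\eps)$. Then
\[
G(j\mu^2)\le jG(\mu^2)\le jt\log N\le\Lambda^*(j/k)+\Lambda_t,
\]
and $\Lambda_t\to0$ because $\gamma(t)<0$. So the supremum is bounded.\qed

\appendix
\section{Verification of the one-sample curves}

We prove the three parts of Theorem~\ref{thm3}, writing $K=K_\Theta$.

(a) The divergence from a product measure is at least the sum of the marginal divergences, so $K\ge\Lambda$. For the other direction we use the Gaussian representation of permanents, which Han and Niles-Weed \cite{HN} applied to permutation mixtures. Let $c^2=1/(1+\eps)$ and $Y=\sqrt{(1+\eps)x}\,a+Z$. For $w\in\mathbf R^N$, let $Q_w$ be the law of $c\,w'+\sqrt{1-c^2}\,Z'$, where $w'$ is a uniform permutation of $w$ and $Z'$ is new noise. The mixture that defines $K(x)$ is $EQ_Y$. By convexity and Jensen's inequality,
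\[
K(x)\le E\log B(Y),\qquad B(w)=\int(dQ_w/d\nu^N)^2\,d\nu^N.
\]
Let $H_j$ be the orthonormal Hermite polynomials. By Mehler's formula, $N!\,B(w)$ is the permanent of the matrix with entries $\sum_jc^{2j}H_j(w_m)H_j(w_n)$. By Wick's formula, this permanent is $E\prod_n|\Gamma(w_n)|^2$, where $\Gamma=\sum_{j\ge0}c^j\Gamma_jH_j$ and the $\Gamma_j$ are i.i.d.\ standard complex normal.

Let $g_n$ be the density of $Y_n$ with respect to $\nu$, and $\bar g=N^{-1}\sum g_n$. Then $\sum_nE\log\bar g(Y_n)=\Lambda((1+\eps)x)$. By Jensen's inequality and the inequality of arithmetic and geometric means,
\[
E\log B(Y)-\Lambda((1+\eps)x)\le\log\frac1{N!}E\prod_n\int|\Gamma|^2\frac{g_n}{\bar g}\,d\nu
\le\log\frac1{N!}E\Big(\sum_jc^{2j}|\Gamma_j|^2\Big)^N.
\]
Expand the power and use $E|\Gamma_j|^{2m}=m!$. The right-hand side is then at most
\[
-\sum_{j\ge1}\log(1-c^{2j})=\sum_{m\ge1}\frac1{m[(1+\eps)^m-1]}\le\frac2\eps.
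\]

(b) For orthonormal vectors, keeping only the true term of the ALR gives $K(x)\ge x/2-\log M$. Applying Jensen's inequality to the other terms gives, with $Z$ a scalar,
\[
K(x)\le E\log\big(1+M^{-1}e^{x/2+\sqrt xZ}\big)\le\log2+\big((1+\eps)x/2-\log M\big)_++E(\sqrt xZ-\eps x/2)_+.
\]
The last term is at most $1/\eps$, because $t_+\le e^{\eps t}/\eps$.

On a homogeneous class the uniform prior minimizes the divergence, by convexity and invariance. The cyclic intervals include $\lfloor T/\ell\rfloor\ge T/(2\ell)$ disjoint ones, so the upper bound carries over to them. For the lower bound let $0<\eps\le\frac12$, and consider the intervals that start at multiples of $\lceil\eps\ell\rceil$. There are at most $2T/(\eps\ell)$ of them, and every member of $\Theta$ has inner product at least $1-\eps$ with one of them. Insert their average likelihood ratio, at strength $(1-\eps)^2x$, into the variational formula for the divergence. This gives $K(x)\ge(1-\eps)^2x/2-\log[2T/(\eps\ell)]$.

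(c) The mutual information $x/2-K(x)$ is at most its value $\frac d2\log(1+x/d)$ for a normal input of the same energy. So $K\ge S_d$.

Given $Y=\sqrt x\,\theta+Z$, the signal has the von Mises--Fisher law with concentration $\kappa=\sqrt x\,|Y|$. Let $A$ be the length of its mean. Its second moment along the mean direction is $1-(d-1)A/\kappa$, and this is at least $A^2$. Hence $\kappa^2\ge(d-1)^2A^2/(1-A^2)^2$. Let $d\ge2$ and $r=2K'(x)=EA^2$. Since $E\kappa^2=x(x+d)$, Jensen's inequality gives
\[
\frac r{(1-r)^2}\le\frac{x(x+d)}{(d-1)^2}.
\]
Let $b=d^2/(d-1)^2$. As $2S_d'(x)=x/(x+d)$, the last display implies $K'(x)\le S_d'(bx)$, and so $K(x)\le S_d(bx)$. This suffices if $b\le1+\eps$. Otherwise, and also when $d=1$, we have $d\le4/\eps$. Then
\[
K(x)\le x/2\le S_d((1+\eps)x)+\tfrac d2\log(1+1/\eps),
\]
and the last term is bounded in terms of $\eps$.\qed

\end{document}
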